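\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\mathrm d}

\begin{document}

\title{String tension of three-dimensional U(1) lattice gauge theory\\
with the Wilson action, up to a power of the coupling}
\author{Claude}
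\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the weak-coupling string tension of three-dimensional U(1) lattice
gauge theory with the Wilson action up to a power of $\beta$. For every nonzero
charge it equals $\exp(-S\beta/2+O(\log\beta))$, where $S$ is the least Wilson
action of a lattice monopole and $2.24<S/2<2.35$. The best earlier estimate, due
to Tomar, is a lower bound for unit charge with an exponent above $941$. The true
exponent is strictly smaller than the value $2.494\ldots$ that belongs to the
Villain action. We place the Wilson loop between two averages of Villain loops
with independent couplings, and estimate both by inequalities for Gaussian sums
over lattices. No cluster expansion is needed. As a corollary, closed subgroups
of U($N$) containing the scalars have string tension at least $ce^{-2.35N\beta}$
at every coupling.
\end{abstract}

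\section{Introduction}

\subsection{The model and the main result}

In Polyakov's picture \cite{Po77} of three-dimensional U(1) gauge theory, the
string tension at weak coupling is of the order of the square root of the
density of monopoles. Tomar \cite{To26} recently proved that the tension of the
Wilson action is positive at every coupling. Here we prove the quantitative
prediction for that action, from both sides and for all charges.

\begin{definition}[Wilson loops and string tension]
Let $\Lambda\subset\Z^3$ be a finite box with angles $\theta\in\R/2\pi\Z$ on its
oriented edges. Write $\theta_p$ and $\theta_\Gamma$ for their sums around a
plaquette $p$ and a loop $\Gamma$. The \emph{Wilson measure}, with free boundary
conditions, has density proportional to $\prod_pe^{\beta\cos\theta_p}$. For a
coordinate rectangle $\Gamma$ of sides $R,T\ge1$ and an integer $q\ne0$, put
\[
W^q_\beta(R,T):=\sup_{\Lambda\supseteq\Gamma}\langle\cos q\theta_\Gamma\rangle_{\Lambda,\beta},
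\qquad
\sigma_q(\beta):=\liminf_{\min(R,T)\to\infty}\frac{-\log W^q_\beta(R,T)}{RT}.
\]
\end{definition}

\begin{definition}[Monopole action]
A \emph{flow} is a real antisymmetric function $\varphi$ on the oriented
nearest-neighbour bonds of $\Z^3$, and $\dv\varphi(x):=\sum_{y\sim x}\varphi(x,y)$.
A \emph{unit monopole} is a flow with $|\varphi_e|\le\pi$ for all $e$ and
$\dv\varphi=2\pi\delta_0$. Counting each bond once, put
\[
S:=\inf\Bigl\{\sum_e(1-\cos\varphi_e):\ \varphi\text{ a unit monopole}\Bigr\}.
\]
\end{definition}

\begin{theorem}[Main theorem]\label{thm:main}
We have $2.24<S/2<2.35$, and there are absolute constants $c>0$ and
$C,\beta_0<\infty$ such that the following hold for every integer $q\neq0$.
\begin{enumerate}
\item[(a)] For every $\beta>0$, every rectangle $\Gamma$ of sides $R,T\ge1$ and
every box $\Lambda\supseteq\Gamma$,
\[
\langle\cos q\theta_\Gamma\rangle_{\Lambda,\beta}\le e^{-\sigma_q(\beta)RT},
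\qquad\text{and}\qquad
\sigma_q(\beta)\ge c\,(1+\beta)^{-C}e^{-S\beta/2}.
\]
\item[(b)] For every $\beta\ge\beta_0$, $\ \sigma_q(\beta)\le|q|\,\beta^{C}e^{-S\beta/2}$.
\end{enumerate}
In particular $\log\sigma_q(\beta)=-S\beta/2+O(\log\beta)$ as $\beta\to\infty$ at
fixed $q$.
\end{theorem}

The main theorem of \cite{To26} treats $q=1$ and gives, for large $\beta$,
$\sigma_1(\beta)\ge c(K\beta)^{-1/2}e^{-2.49436K\beta}$ with $K>377.38$. Its
exponent thus exceeds $941$. Part (a) lowers the exponent to $S/2$, and part (b)
shows that no smaller exponent is possible. We do not determine the power of
$\beta$, and our $C$ is large.

\begin{corollary}[Groups containing the scalars]\label{cor:groups}
Let $\mathsf G$ be a closed subgroup of $\mathrm U(N)$ containing all scalar
unitary matrices, and take the plaquette weight
$\exp(\beta\operatorname{Re}\operatorname{Tr}U_p)$ with free boundary conditions.
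With an absolute constant $c>0$, for all $\beta>0$, all rectangles $\Gamma$ of
sides $R,T$ and all boxes $\Lambda\supseteq\Gamma$,
\[
|\langle\operatorname{Tr}U_\Gamma\rangle|\le Ne^{-\sigma_1(N\beta)RT}
\le N\exp\bigl(-c\,e^{-2.35N\beta}RT\bigr).
\]
\end{corollary}

\subsection{Background}

\emph{The Villain action.} Let $G$ be the Green function of $\Z^3$, with
$-\Delta G=\delta_0$; then $G(0)=0.252731\ldots$ \cite{Wa39}. For the Villain
action, G\"opfert and Mack \cite{GM82} proved by cluster expansions that the
tension is at least $c\beta^{-1/2}e^{-\pi^2G(0)\beta}$ for large $\beta$. For
bounds from above in that model, see Ito \cite{It82}. The exponent
$\pi^2G(0)=2.494\ldots$ is also the one commonly set against simulations of the
Wilson action, for instance in \cite[Section~3]{AT19}. By
Theorem~\ref{thm:main}, the Wilson tension is larger than this formula by a
factor that grows exponentially in $\beta$.

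\emph{The Wilson action.} Logarithmic confinement at all couplings is due to
Glimm and Jaffe \cite{GJ77}; see also \cite{Fr79,Ch26}. A linear potential for
U($N$) is asserted in \cite{Yo82}, by an argument that we have not checked and
do not use. The work closest to ours is \cite{To26}. There the Wilson weight is
written as a mixture of Villain weights, each coupling is rounded up to $K\beta$
or to $\infty$, and the expansions of \cite{GM82} are extended to the resulting
random domains. The factor $K$ in the exponent comes from the rounding.

\emph{Related work.} From \cite{To26} we take the idea of proving confinement by
combining the Hartman--Watson mixture \cite{HW74} with monotonicity in the
Villain couplings. The mixture was used earlier for the XY model
\cite{AHPS,DEG26}. Our other main tool is the set of inequalities of Regev and
Stephens-Davidowitz \cite{RS17}. They are related to those of Fr\"ohlich and Park
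\cite{FP78}, and they were applied to height functions in \cite{AHPS}. The
reduction to two-dimensional layers in Section~\ref{sec:lower} parallels the
heuristic description of the theory at positive temperature
\cite[Section~3.3]{AT19}.

\subsection{Strategy}

\emph{(i) Comparison} (Section~\ref{sec:comp}). We keep the couplings random. The
Wilson loop lies between the averages of the Villain loop under two product
laws. Averaging a Gaussian weight over one coupling restores the Wilson action
$1-\cos\varphi$, and this is how $S$ enters.

\emph{(ii) Localization of the monopole} (Section~\ref{sec:mono}). Restricting
the variational problem for $S$ to a ball of radius $r$ changes its value by at
most a negative power of $r$. Balls of radius $\beta^C$ are therefore enough.

\emph{(iii) Lower bound} (Section~\ref{sec:lower}). We cut the dual lattice into
layers of thickness $H\approx\beta^C$, and the layers into blocks of side
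$L\approx e^{S\beta/2}$. The smeared dual field hardly fluctuates inside a block,
and the monopoles of the block hold its mean close to an integer. A planar
Peierls estimate then gives $\sigma_q\ge1/(LH)$.

\emph{(iv) Upper bound} (Section~\ref{sec:upper}). We spread the jump of the dual
field across the rectangle over a width $w$. Up to powers of $\beta$, this costs
$q^2/w+we^{-S\beta}$ per unit area. The profile is adapted to the couplings, so
that tightly bound pairs of monopoles do not contribute.

Section~\ref{sec:proof} assembles these steps, and Section~\ref{sec:cor} proves
the corollary. Sections~\ref{sec:lower} and~\ref{sec:upper} are independent of
each other. Neither uses the area law of \cite{GM82} or of \cite{To26}.

\subsection{Conventions}

\emph{The dual lattice.} We label the unit cube $\prod_\mu[x_\mu-1,x_\mu]$ by the
\emph{site} $x\in\Z^3$. Plaquettes then correspond to \emph{bonds} between
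neighbouring sites. A bond is \emph{inside} a set $X$ if both of its ends are in
$X$, and it \emph{touches} $X$ if at least one is. We write $|x|$ for the maximum
norm and $X^{+r}$ for the set of sites within distance $r$ of $X$. Norms and
inner products are those of $\ell^2$. With $\nabla\phi(x,y):=\phi(y)-\phi(x)$ we
have $\langle\nabla\phi,\varphi\rangle=-\langle\phi,\dv\varphi\rangle$ for
finitely supported $\phi$. We put
\[
\cA(u):=1-\cos\min(|u|,\pi)\quad(u\in\R),\qquad\cA(\varphi):=\sum_e\cA(\varphi_e).
\]
If $X$ is a box with at most $s$ sites on each side and $\bar\phi$ is the mean of
$\phi$ on $X$, the Poincar\'e inequality reads
\begin{equation}\label{eq:poinc}
\sum_{x\in X}(\phi(x)-\bar\phi)^2\le\frac{s^2}4\sum_{e\text{ inside }X}(\nabla\phi)_e^2 .
\end{equation}

\emph{Constants.} The letters $c,C$ denote positive absolute constants that may
change from line to line. In Sections~\ref{ssec:one}, \ref{sec:lower}
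and~\ref{sec:upper}, $\beta$ exceeds a sufficiently large absolute constant.

\section{From the Wilson action to independent Villain couplings}\label{sec:comp}

In this section we collect the correlation inequalities, compare the Wilson loop
with two product averages, and estimate the law of one coupling.

\subsection{Monotonicity}

\begin{lemma}\label{lem:mono}
(a) $\langle\cos q\theta_\Gamma\rangle_{\Lambda,\beta}$ is nonnegative and
nondecreasing in $\beta$ and in $\Lambda$. (b) If $k,l$ are powers of two, then
$W^q_\beta(R,T)^{kl}\le W^q_\beta(kR,lT)$.
\end{lemma}

\begin{proof}
Part (a) is Ginibre's inequality \cite{Gi70}; see \cite[Theorem~2.1]{To26}. Part
(b) is the usual reflection argument \cite{Se78}. Take a lattice plane that
contains a side of $\Gamma$ of length $T$ and is perpendicular to the rectangle,
and take $\Lambda$ symmetric about it. Given the angles in the plane, the two
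halves are independent mirror images. Let $\Psi$ be the conditional expectation
of the product of $e^{iq\theta}$ along the other three sides of $\Gamma$. Then
$\langle\cos q\theta_\Gamma\rangle^2\le\langle|\Psi|^2\rangle$, and the right
side is the expectation of the loop of sides $2R,T$. Hence
$W^q_\beta(R,T)^2\le W^q_\beta(2R,T)$. Now iterate in both variables.
\end{proof}

\subsection{Gaussian sums and the dual representation}

For a positive definite form $Q$ on a finite-dimensional real vector space and a
closed subgroup $\cL$ with Haar measure $dy$, put
\[
f_{\cL,Q}(x):=\int_\cL e^{-Q(x+y)/2}\,dy\Big/\int_\cL e^{-Q(y)/2}\,dy .
\]

\begin{lemma}[Gaussian sums]\label{lem:gauss}
(a) $e^{-Q(x)/2}\le f_{\cL,Q}(x)\le1$.

(b) $f_{\cL,Q}(x+y)\ge f_{\cL,Q}(x)^2f_{\cL,Q}(y)^2$.

(c) Let $\cL$ be discrete, and let $(\cL',Q')$ be a closed subgroup and a
positive definite form in a second space. Let $A$ be a linear map into that
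space, defined on a subspace containing $\cL$ and $x$. If $A\cL\subseteq\cL'$ and
$Q'\circ A\le Q$, then $f_{\cL,Q}(x)\le f_{\cL',Q'}(Ax)$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the $Q$-orthogonal projection whose kernel is the largest subspace
in $\cL$. Then $\Pi\cL$ is discrete and $f_{\cL,Q}(x)=f_{\Pi\cL,Q}(\Pi x)$. So we
may assume that all groups are discrete. In (a), the lower bound follows by
pairing $y$ with $-y$, and the upper bound by Poisson summation.

Regev and Stephens-Davidowitz \cite[Theorem~2.1, Propositions~4.2 and~4.3]{RS17}
prove that $f(x)^2f(y)^2\le f(x+y)f(x-y)$, and that $f_{\cL,Q}(x)$ does not
decrease when $Q$ is lowered or $\cL$ is enlarged. Their lattices have full rank.
The general case follows by adjoining $k$ times a complementary lattice and
letting $k\to\infty$. The first inequality and (a) give (b).

For (c), map $y\mapsto(y,Ay)$ and give the target the form
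$\epsilon Q\oplus(1-\epsilon)Q'$. Its pullback is at most $Q$, and the image of
$\cL$ lies in $\cL\oplus\cL'$. The two monotonicity statements give
\[
f_{\cL,Q}(x)\le f_{\cL,\epsilon Q}(x)\,f_{\cL',(1-\epsilon)Q'}(Ax)\le f_{\cL',(1-\epsilon)Q'}(Ax),
\]
and we let $\epsilon\downarrow0$.
\end{proof}

Put $\gamma_t(u):=\sqrt{2\pi t}\,e^{-tu^2/2}$. The \emph{Villain weight} at
coupling $t>0$ is
\[
\sum_{m\in\Z}\gamma_t(u+2\pi m)=\sum_{k\in\Z}e^{-k^2/(2t)}e^{iku}.
\]
Let $V$ be the set of cubes of $\Lambda$, and extend functions on $V$ by $0$.
Give each bond $e$ touching $V$, that is, each plaquette of $\Lambda$, a Villain
weight with coupling $t_e$. Put $Q_t(y):=\sum_ey_e^2/t_e$ and
$f_{V,t}:=f_{\nabla\Z^V,Q_t}$.

By symmetry we may take $\Gamma=\partial([0,R]\times[0,T]\times\{0\})$. Let $n$
be the flow equal to $q$ on the bonds $(x,x+e_3)$ with
$x\in[1,R]\times[1,T]\times\{0\}$, and to $0$ on all other bonds. Expand the
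weights in Fourier series and integrate against normalized Haar measure. Since
every integer $2$-cycle of a box is a boundary, the Villain partition function
and loop are
\begin{equation}\label{eq:dual}
Z_t=\sum_{h\in\Z^V}e^{-Q_t(\nabla h)/2},\qquad
\langle\cos q\theta_\Gamma\rangle_{\Lambda,t}=f_{V,t}(n).
\end{equation}

\subsection{The Hartman--Watson mixture and two product laws}

By \cite[Theorem~1.3]{HW74}, see also \cite[Lemma~2.2]{To26}, there is a
probability measure $\omega=\omega_\beta$ on $(0,\infty)$ such that
\begin{equation}\label{eq:HW}
\int e^{-\nu^2/(2t)}\,\omega(dt)=I_{|\nu|}(\beta)/I_0(\beta)\qquad(\nu\in\R).
\end{equation}
Put $g(u):=I_0(\beta)\int\gamma_t(u)\,\omega(dt)=\int_\R I_{|\nu|}(\beta)e^{i\nu u}\,d\nu$.
By \eqref{eq:HW} at integer $\nu$,
\begin{equation}\label{eq:period}
\sum_{m\in\Z}g(u+2\pi m)=e^{\beta\cos u}.
\end{equation}
Let $\tilde\omega$ be the probability measure proportional to
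$\sqrt t\,\omega(dt)$. We write $\E$ and $\tilde\E$ for expectations over
independent couplings of law $\omega$ and $\tilde\omega$, respectively.

\begin{proposition}[Two-sided comparison]\label{prop:sandwich}
$\E f_{V,t}(n)\le\langle\cos q\theta_\Gamma\rangle_{\Lambda,\beta}\le\tilde\E f_{V,t}(n)$.
\end{proposition}

\begin{proof}
Put $\tilde Z_t:=Z_t/\prod_e\sqrt{2\pi t_e}$. By \eqref{eq:period} and
\eqref{eq:dual},
\[
\langle\cos q\theta_\Gamma\rangle_{\Lambda,\beta}
=\frac{\E[Z_tf_{V,t}(n)]}{\E Z_t}=\frac{\tilde\E[\tilde Z_tf_{V,t}(n)]}{\tilde\E\tilde Z_t}.
\]
Both $Z_t$ and $f_{V,t}(n)$ are nondecreasing in each coupling, by
\eqref{eq:dual} and Lemma~\ref{lem:gauss}(c). On the other hand
$\tilde Z_t=\int\prod_p\sum_me^{-t_p(\theta_p+2\pi m)^2/2}\,d\theta$ is
nonincreasing. Harris's inequality for product measures gives both bounds.
\end{proof}

\subsection{Estimates for one coupling}\label{ssec:one}

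\begin{lemma}\label{lem:one}
Let $|u|\le\pi$ and $|b|\le\frac1{10}$. Then:
\begin{enumerate}
\item[(a)] $\int e^{-tu^2/2}\,d\tilde\omega\ge e^{-\beta\cA(u)}-e^{-2\beta}$, and
$\tilde\omega(t>12\beta)\le e^{-6\beta}$;
\item[(b)] $\int e^{-tu^2/2}\,d\omega\le C\beta e^{-\beta\cA(u)}$, and
$\omega(t<0.9\beta)\le e^{-\beta/200}$;
\item[(c)] $\displaystyle\int_{t\ge0.9\beta}\exp\Bigl(\frac{\beta^2\sin^2b}{2t}-\beta b\sin b\Bigr)d\omega
\le(1+e^{-\beta/5})\,e^{-(\beta-C)\cA(b)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:glow}
g(u)\ge e^{\beta\cos u}-e^{-\beta}\qquad(|u|\le\pi).
\end{equation}
The computation is familiar from the winding of planar Brownian motion
\cite{Yor80}. Schl\"afli's formula \cite[10.32.4]{DLMF} reads
\[
I_{|\nu|}(\beta)=\frac1{2\pi}\int_{-\pi}^\pi e^{\beta\cos y-i\nu y}\,dy
-\frac{\sin\pi|\nu|}\pi\int_0^\infty e^{-\beta\cosh s-|\nu|s}\,ds .
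\]
For $|u|<\pi$, multiply by $e^{i\nu u-\epsilon|\nu|}$ and integrate over $\nu$.
The first term gives a Poisson integral, which tends to $e^{\beta\cos u}$ as
$\epsilon\downarrow0$. The second gives
\[
-\frac1\pi\int_0^\infty e^{-\beta\cosh s}\sum_\pm\frac{\pi\pm u}{(\pi\pm u)^2+(s+\epsilon)^2}\,ds\ \ge\ -e^{-\beta}.
\]
This proves \eqref{eq:glow}, the case $|u|=\pi$ being trivial.

The power series of $I_\nu$ gives
$I_\nu(\beta)/I_0(\beta)\le(\beta/2)^\nu/\Gamma(\nu+1)\le(e\beta/2\nu)^\nu$. By
Markov's inequality and \eqref{eq:HW} with $\nu=s$,
\begin{equation}\label{eq:tail}
\omega(t>s)\le(e^{3/2}\beta/2s)^s\le e^{-s}\qquad(s\ge7\beta).
\end{equation}

(a) The integral equals $g(u)/g(0)$, and $g(0)\le e^\beta$, so the first bound
follows from \eqref{eq:glow}. Also $g(0)\ge e^\beta/2\ge I_0(\beta)/2$, whence
$d\tilde\omega/d\omega\le2\sqrt{2\pi t}$. The second bound now follows from
\eqref{eq:tail}.

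(b) By \eqref{eq:period} and \eqref{eq:glow},
$\int_{|y|\ge|u|}g(y)\,dy\le2\pi e^{\beta\cos u}$. Since $\gamma_t/2\pi$ is the
normal density of variance $1/t$, a standard normal variable $X$ satisfies
\[
\int\PP(|X|\ge|u|\sqrt t)\,d\omega\le e^{\beta\cos u}/I_0(\beta)\le C\sqrt\beta\,e^{-\beta\cA(u)}.
\]
For $t\le7\beta$ the integrand is at least $c\beta^{-1/2}e^{-tu^2/2}$, and
\eqref{eq:tail} covers larger $t$. This gives the first bound. The second follows
from it by Markov's inequality with $u=1$, since $\cA(1)>0.459$.

(c) With $\nu:=\beta\sin b$, the integrand is
$\int_\R e^{\nu(y-b)}\gamma_t(y)\,dy/2\pi$. For $t\ge0.9\beta$ we have
$\nu^2/2t\le\beta/180$ and $|\nu/t-b|\le\frac19$. So the range $|y-b|>1$
contributes at most
\[
2\exp\bigl(\beta/180-0.45(8/9)^2\beta\bigr)\le e^{-\beta/5}e^{-\beta\cA(b)}.
\]
On the range $|y-b|\le1$ we integrate over all $t$ and use
$g(y)\le e^{\beta\cos y}$. Its contribution is at most
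$e^{\beta\cos b}\,\Upsilon(b)/(2\pi I_0(\beta))\le e^{-\beta\cA(b)}\Upsilon(b)/\Upsilon(0)$,
where
\[
\Upsilon(b):=\int_{-1}^1\exp\bigl(\beta[\cos b\,(\cos s-1)+\sin b\,(s-\sin s)]\bigr)\,ds .
\]
The function $\Upsilon$ is even. The bracket is at most $-0.4s^2$, and its first
two derivatives in $b$ are $O(s^2)$. Hence
$|\Upsilon''(b)|\le C\beta^{-1/2}\le C\Upsilon(0)$, and
$\Upsilon(b)/\Upsilon(0)\le1+Cb^2\le e^{C\cA(b)}$.
\end{proof}

\section{The monopole action: bounds and localization}\label{sec:mono}

In this section we estimate $S$ and compare it with its finite-volume versions.
The Coulomb flow $\varphi^0:=-2\pi\nabla G$ has divergence $2\pi\delta_0$. It
satisfies $|\varphi^0_e|\le C|x|^{-2}$ on the bonds at $x\ne0$, by
\cite[Theorem~4.3.1]{LL10}.

\begin{lemma}\label{lem:S}
(a) $4.48<S<4.70$. (b) Let $|\varphi|\le\pi$, and let $X$ consist of one or two
sites with $|\sum_{x\in X}\dv\varphi(x)|\ge4\pi$. Then the at most $12$ bonds
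leaving $X$ have total action greater than $5.6$.
\end{lemma}

\begin{proof}
For $0\le y\le0.7$, the maximum of $yu-\cA(u)$ on $[0,\pi]$ is attained at
$u=\arcsin y$, as one sees by comparing with $u=\pi$. It equals
$\int_0^y\arcsin s\,ds$. Evaluating at $y=0.7$ and $y=0.55$, and using the
convexity of $\arcsin$, we get for $|u|\le\pi$
\begin{equation}\label{eq:tangent}
\cA(u)\ge0.7|u|-0.26,\qquad\cA(u)\ge yu-0.515y^2\quad(|y|\le0.55).
\end{equation}
The first inequality gives (b), since $2.8\pi-12\cdot0.26>5.6$.

On the six bonds leaving the origin, $\varphi^0=\pi/3$. On all other bonds
$|\varphi^0|<0.55$, because $0<G\le G(0)-\frac16$ off the origin. If $\varphi$ is
a square-summable unit monopole, summation by parts gives
$\langle\varphi^0,\varphi\rangle=4\pi^2G(0)$, and therefore
\[
\sum_{e\not\ni0}\varphi^0_e\varphi_e=E_1:=4\pi^2\bigl(G(0)-\tfrac16\bigr)=3.397\ldots
\]
Taking $\varphi=\varphi^0$ shows that $S\le3+E_1/2<4.70$. A unit monopole of
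finite action is square-summable. Apply the first inequality of
\eqref{eq:tangent} on the bonds at the origin, and the second with
$y=\varphi^0_e$ elsewhere. This gives $S\ge1.4\pi-1.56+0.485E_1>4.48$.
\end{proof}

For an integer $\rho\ge1$, let $\chi_\rho(x)$ be $1$ for $|x|\le\rho$, $0$ for
$|x|\ge2\rho$, and linear in $|x|$ in between. The flow $\chi_\rho\varphi$ is
obtained by multiplying $\varphi(x,y)$ by $\frac12(\chi_\rho(x)+\chi_\rho(y))$.
Then
\begin{equation}\label{eq:cutoff}
\dv(\chi_\rho\varphi)(x)=\chi_\rho(x)\dv\varphi(x)+\tfrac12\sum_{y\sim x}\nabla\chi_\rho(x,y)\,\varphi(x,y).
\end{equation}
Let $S_r$ be the minimum of $\cA(\varphi)$ over the flows with $|\varphi|\le\pi$
and $\dv\varphi=2\pi\delta_0$ on $\{|x|\le r\}$.

\begin{lemma}[Localization]\label{lem:local}
There is $c_0>0$ such that, for all large $r$, some unit monopole
$\varphi^{(r)}$ equals $\varphi^0$ on the bonds touching $\{|x|>r\}$ and has
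$\cA(\varphi^{(r)})\le S_r+Cr^{-c_0}$. In particular
$S-Cr^{-c_0}\le S_r\le S$.
\end{lemma}

\begin{proof}
We use a form of the hole-filling argument \cite{Wi71}. Let $\varphi$ attain
$S_r$, and let $\tau(\rho)$ be its action on the bonds inside $\{|x|\ge\rho\}$.
Let $\rho\le r/4$. By \eqref{eq:cutoff}, the function
$d:=\dv(\chi_\rho(\varphi-\varphi^0))$ is supported in the annulus
$\Omega:=\{\rho\le|x|\le2\rho\}$. It has sum zero, and
\[
\|d\|^2\le C\rho^{-2}\sum_{e\text{ inside }\Omega}(\varphi_e-\varphi^0_e)^2 .
\]
The annulus is a union of six overlapping boxes, so it satisfies a Poincar\'e
inequality with constant $C\rho^2$. Solving the Neumann problem in $\Omega$ gives
a flow $\psi$ on the bonds inside $\Omega$ with $\dv\psi=-d$ and
$\|\psi\|\le C\rho\|d\|$.

The flow $\varphi':=\varphi^0+\chi_\rho(\varphi-\varphi^0)+\psi$ has divergence
$2\pi\delta_0$. It equals $\varphi$ on the bonds touching $\{|x|<\rho\}$ and
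$\varphi^0$ on those touching $\{|x|>2\rho\}$. As $u^2\le C\cA(u)$ on
$[-\pi,\pi]$, there is an absolute $C_1>1$ with
\begin{equation}\label{eq:splice}
\sum_{e\text{ inside }\{|x|\ge\rho\}}(\varphi'_e)^2\le C_1\bigl(\tau(\rho)-\tau(4\rho)\bigr)+C_1/\rho .
\end{equation}
Let $\rho$ run over the powers of $4$ in $[\sqrt r,r/4]$. If one of them has
$C_1(\tau(\rho)-\tau(4\rho))\le\tau(\rho)$, choose it. Otherwise
$\tau(4\rho)\le(1-1/C_1)\tau(\rho)$ for all of them, and we choose the largest,
which has $\tau(\rho)\le Cr^{-c}$. In both cases \eqref{eq:splice} is at most
$\tau(\rho)+Cr^{-c_0}$, which is less than $\pi^2$. So $|\varphi'|\le\pi$, and
$\cA(\varphi')\le(S_r-\tau(\rho))+\tau(\rho)+Cr^{-c_0}$.
\end{proof}

\section{The lower bound: layers and a Peierls estimate}\label{sec:lower}

In this section the couplings are independent with law $\tilde\omega$. We prove
the area law for rectangles aligned with a coarse grid.

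\begin{proposition}\label{prop:lower}
There are powers of two $H,L$, depending only on $\beta$, with
$LH\le\beta^Ce^{S\beta/2}$, such that $W^q_\beta(aL,bH)\le e^{-ab}$ for all
integers $a,b\ge1$ and $q\ne0$.
\end{proposition}

\subsection{Cells and their activities}

Let $H$ be the least power of two with $H\ge\beta^5$ and $H^{c_0}\ge\beta$. Put
$j:=\chi_{H/8}\,\varphi^{(H/16)}$. This flow lives on the bonds inside
$\{|x|\le H/4\}$. By Lemma~\ref{lem:local} and \eqref{eq:cutoff},
\[
|j|\le\pi,\qquad\cA(j)\le S+C/\beta,\qquad\dv j=2\pi(\delta_0-\mu),
\]
where $\sum_x\mu(x)=1$ and $|\mu|\le CH^{-3}$.

The \emph{cells} are the translates $B$ of $[1,H]^3$ by $H\Z^3$. The centre $x_B$
is the corresponding translate of $(H/2,H/2,H/2)$. Let $j_B$ and $\mu_B$ be the
translates of $j$ and $\mu$ by $x_B$, and write
$\mu_B(\phi):=\langle\mu_B,\phi\rangle$. With $\kappa:=1+1/\beta$, put
\[
v_B:=1+\frac\kappa{4\pi^2}\sum_et_e\,j_{B,e}^2,\qquad\zeta_B:=e^{-2\pi^2v_B}<10^{-8}.
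\]
The \emph{activities} $\zeta_B$ are independent and identically distributed.
Since $\langle j_B,\nabla\phi\rangle=2\pi(\mu_B(\phi)-\phi(x_B))$, the
Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cell}
\frac{(\mu_B(\phi)-\phi(x_B))^2}{v_B}\le\frac1\kappa\sum_{e\text{ inside }B}\frac{(\nabla\phi)_e^2}{t_e}.
\end{equation}

\begin{lemma}[Mean activity]\label{lem:activity}
$\tilde\E\zeta_B\ge\beta^{-C}e^{-S\beta}$.
\end{lemma}

\begin{proof}
By independence, Jensen's inequality and Lemma~\ref{lem:one}(a),
\[
e^{2\pi^2}\tilde\E\zeta_B\ge\prod_e\Bigl(\int e^{-t(j_e/\kappa)^2/2}d\tilde\omega\Bigr)^{\kappa^3}
\ge\Bigl(e^{-\beta\cA(j)}\prod_e\bigl(1-e^{-\beta(1+\cos(j_e/\kappa))}\bigr)\Bigr)^{\kappa^3}.
\]
The products run over at most $3H^3\le\beta^C$ bonds. If $|j_e|\le\pi/2$, the
last factor is at least $1-e^{-\beta}$. There are at most four other bonds,
because $\cA(j)<5$. For them $|j_e|/\kappa\le\pi-\pi/(\beta+1)$, so the factor is
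at least $c/\beta$. Finally $\kappa^3\beta\cA(j)\le S\beta+C$.
\end{proof}

\subsection{Blocks and links}

Let $K$ be the least integer with $4^K\tilde\E\zeta_B\ge\beta$, and put
$L:=2^KH$. By Lemma~\ref{lem:activity}, $K\le C\beta$ and
$LH\le\beta^Ce^{S\beta/2}$.

The \emph{blocks} are the translates of $[1,L]\times[1,H]\times[1,L]$ by
$L\Z\times H\Z\times L\Z$; each consists of $4^K$ cells. We take $R=aL$, $T=bH$,
and for $V$ any sufficiently large box made of blocks. The blocks of $V$ with the
same range of $x_2$ form a \emph{layer}. A \emph{link} $ij$ is a pair of blocks
of one layer with a common face. Thus each layer is a rectangle of the square
lattice. Let $n_{ij}$ be the common value of $n$ on the bonds from $i$ to $j$,
and let $t_{ij}$ be the largest coupling on the bonds inside $i\cup j$.

Let $\lambda$ be a large absolute constant, fixed in Lemma~\ref{lem:pin}. A block
is \emph{good} if its cells have $\sum_B\zeta_B\ge\lambda$ and all couplings
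inside it are at most $12\beta$. A link is \emph{good} if both of its blocks are
good and $t_{ij}\le12\beta$. Other links are \emph{bad}.

The sum $\sum_B\zeta_B$ over a block has mean at least $\beta$ and variance at
most its mean. A link has at most $\beta^Ce^{S\beta}$ bonds, and $S<6$. So by
Chebyshev's inequality and Lemma~\ref{lem:one}(a), each link is bad with
probability at most $\varepsilon=\varepsilon(\beta)$, where $\varepsilon\to0$ as
$\beta\to\infty$. Links without common blocks are independent, and each link
shares a block with at most six others. Hence
\begin{equation}\label{eq:bad}
\text{any $k$ given links are all bad with probability at most }\varepsilon^{k/7}.
\end{equation}

\subsection{The coarse model}

Fix the couplings. In each good block, \emph{select} a family of cells with
$\lambda\le\sum_B\zeta_B\le\lambda+1$. For a good block $i$, let $\xi$ be the
Gaussian function on $i$ with $\sum_x\xi(x)=0$ and density proportional to
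$\exp(-\|\nabla\xi\|^2/(96\beta^2))$, where only bonds inside $i$ are counted.
Put
\[
\vartheta_B(u):=\sum_{k\in\Z}\zeta_B^{k^2}e^{2\pi\mathrm iku}\ \propto\ \sum_{k\in\Z}e^{-(u-k)^2/(2v_B)},
\qquad
U_i(u):=\E_\xi\prod_{B\subset i\text{ selected}}\vartheta_B(u+\mu_B(\xi)).
\]
For the other blocks put $U_i:=1$. Let $J_{ij}:=10$ on good links and
$J_{ij}:=\min(1,H/(32\beta t_{ij}))$ on bad links. As $H\ge\beta^5$, we have
$J_{ij}\le H/(32\beta t_{ij})$ on all links. For an antisymmetric function $n'$
on the links, define
\begin{equation}\label{eq:coarse}
\cZ(n'):=\int\prod_iU_i(\Phi_i)\prod_{ij}e^{-J_{ij}(\Phi_j-\Phi_i+n'_{ij})^2/2}\,d\Phi .
\end{equation}
The integral is over real values $\Phi_i$, modulo the addition of an integer
constant on each layer.

\begin{lemma}[Comparison with the coarse model]\label{lem:coarse}
$f_{V,t}(n)\le\cZ(n)/\cZ(0)$, and $\cZ(n')\le\cZ(0)$ for every $n'$.
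\end{lemma}

\begin{proof}
Consider vectors $z$ with one coordinate for each bond inside a good block, each
selected cell, and each link (with a fixed orientation). Give them the form
\[
Q'(z):=\frac1{48\beta^2}\sum_ez_e^2+\sum_B\frac{z_B^2}{v_B}+\sum_{ij}J_{ij}z_{ij}^2 .
\]
Let $\cL'$ be the group of vectors
\[
z_e=(\nabla\xi)_e,\qquad z_B=\Phi_{i(B)}+\mu_B(\xi)-k_B,\qquad z_{ij}=\Phi_j-\Phi_i .
\]
Here $\Phi_i\in\R$, $k_B\in\Z$, the function $\xi$ has sum zero on each good
block, and $i(B)$ is the block containing $B$. Identify parameters that differ by
adding one integer to all $\Phi_i$ and $k_B$ of a layer. The parametrization is
then a proper homomorphism. So $\cL'$ is closed, and Haar measure on the
parameters maps to Haar measure on $\cL'$. Summing over $k$ and integrating over
$\xi$, we get $f_{\cL',Q'}(0,0,n')=\cZ(n')/\cZ(0)$. The second claim is now
Lemma~\ref{lem:gauss}(a).

The flow $n$ is not a gradient. For $y=\nabla\phi+sn$ with $\phi\in\R^V$ and
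$s\in\R$, we may therefore define
\[
Ay:=\bigl((\nabla\phi)_e,\ \ \mu_B(\phi)-\phi(x_B),\ \ \bar\phi_j-\bar\phi_i+sn_{ij}\bigr),
\]
where $\bar\phi_i$ is the mean on block $i$. Then $An=(0,0,(n_{ij}))$. Also
$A\nabla\Z^V\subseteq\cL'$: take $\Phi_i=\bar\phi_i$, $\xi=\phi-\bar\phi_i$ and
$k_B=\phi(x_B)$.

It remains to bound the three sums of $Q'(Ay)$. Inside a block $y=\nabla\phi$. So
the first sum is at most $Q_t(y)/(4\beta)$, and the second is at most
$Q_t(y)/\kappa$ by \eqref{eq:cell}. Inside $i\cup j$ we have
$y=\nabla(\phi+sn_{ij}\one_j)$, and \eqref{eq:poinc} gives
\[
(\bar\phi_j-\bar\phi_i+sn_{ij})^2\le\frac2H\sum_{e\text{ inside }i\cup j}y_e^2
\le\frac{2t_{ij}}H\sum_{e\text{ inside }i\cup j}\frac{y_e^2}{t_e}.
\]
A bond lies inside at most four such unions, so the third sum is at most
$Q_t(y)/(4\beta)$. Since $1/\kappa+1/(2\beta)\le1$, Lemma~\ref{lem:gauss}(c)
applies.
\end{proof}

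Write $\dd(u)$ for the distance from $u$ to $\Z$, and $\langle\cdot\rangle_{n'}$
for the expectation defined by \eqref{eq:coarse}.

\begin{lemma}[Pinning]\label{lem:pin}
If $\lambda$ is a large enough absolute constant, then for every $n'$ and every
set $I$ of good blocks,
$\bigl\langle\prod_{i\in I}e^{40\,\dd(\Phi_i)}\bigr\rangle_{n'}\le2^{|I|}$.
\end{lemma}

\begin{proof}
\emph{Step 1 (the fluctuations in a block are small).} Join a cell $B$ to its
block by the nested dyadic boxes of sides $2^kH,H,2^kH$, $0\le k\le K$. By
\eqref{eq:poinc}, the means of $\xi$ on two consecutive boxes differ by at most
$H^{-1/2}\|\nabla\xi\|$. Since $\mu_B$ has sum $1$ and $\|\mu_B\|\le CH^{-3/2}$,
the value $\mu_B(\xi)$ differs from the mean on $B$ by at most
$CH^{-1/2}\|\nabla\xi\|$. Hence $|\mu_B(\xi)|\le(K+C)H^{-1/2}\|\nabla\xi\|$ for
every $\xi$ with sum zero. The centred Gaussian variable $\mu_B(\xi)$ therefore
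has variance at most $48\beta^2(K+C)^2/H\le C/\beta$.

\emph{Step 2 (the shape of $U_i$).} By Jacobi's triple product, $\vartheta_B(u)$
is a constant multiple of $\prod_{k\text{ odd}}(1+2\zeta_B^k\cos2\pi u+\zeta_B^{2k})$.
So the derivative of $\log\vartheta_B$ with respect to $\cos2\pi u$ lies in
$[\zeta_B,3\zeta_B]$. Let $P:=\prod_B\vartheta_B$, over the selected cells of
$i$. The shifts $\mu_B(\xi)$ change $\log P(u)$ by at most
$X:=6\pi\sum_B\zeta_B|\mu_B(\xi)|$. By Jensen's inequality and Step~1, for large
$\beta$,
\[
\E_\xi e^X\le\max_B\E_\xi e^{6\pi(\lambda+1)|\mu_B(\xi)|}\le2,\qquad\E_\xi e^{-X}\ge\tfrac12 .
\]
Thus $P/2\le U_i\le2P$. It follows that $U_i(u)\le4e^{-c\lambda}U_i(u')$ whenever
$\dd(u)\ge\frac1{100}$ and $\dd(u')\le\frac1{200}$.

\emph{Step 3 (one block).} Fix the additive constant of the layer at a block
other than $i$, and condition on all variables except $\Phi_i$. The density of
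$\Phi_i$ modulo $1$ is then proportional to $U_i$ times a periodized Gaussian of
inverse variance $\sum_jJ_{ij}\le40$. By Lemma~\ref{lem:gauss}(a) with $\cL=\Z$,
this periodized Gaussian varies by a factor at most $e^5$. So
$\dd(\Phi_i)\ge\frac1{100}$ has conditional probability at most
$400e^{5-c\lambda}$. The conditional mean of $e^{40\,\dd(\Phi_i)}$ is at most
$e^{0.4}+400e^{25-c\lambda}$, and we choose $\lambda$ to make this at most $2$.
Now remove the blocks of $I$ one at a time.
\end{proof}

\subsection{The Peierls estimate}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Given $\Phi$, let $k_i$ be an integer nearest to $\Phi_i$, and put
$\nu_{ij}:=k_j-k_i+n_{ij}$. Consider one of the $b$ layers that meet the
rectangle. The circulation of $\nu$ around a face of this planar graph equals
that of $n$. It is $|q|$ at one face $o$, it is $-|q|$ at a face $o'$ at distance
$a$ from $o$, and it vanishes at all other faces.

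Rotate $\nu$ by a right angle to get an integer flow from $o$ to $o'$ on the
planar dual. Some self-avoiding path from $o$ to $o'$ carries flow at least $1$
at each step. Keep its first $a$ steps; they avoid the outer face when $V$ is
large. Doing this in all $b$ layers gives a set $\eta$ of $ab$ oriented links on
which $\nu_{ij}\ge1$. It belongs to a fixed family of at most $4^{ab}$ sets. We
identify $\eta$ with the antisymmetric function equal to $1$ on these links.

On a link of $\eta$, the number $u:=\Phi_j-\Phi_i+n_{ij}$ is at least
$1-\dd(\Phi_i)-\dd(\Phi_j)$. Hence
\[
e^{-J_{ij}u^2/2}\le e^{-J_{ij}(u-1)^2/2}\;e^{J_{ij}(\dd(\Phi_i)+\dd(\Phi_j)-1/2)} .
\]
On a bad link the last factor is at most $e^{1/2}<4$. Let $\operatorname{gd}(\eta)$
be the number of good links in $\eta$. They involve at most
$2\operatorname{gd}(\eta)$ blocks, each in at most four links. By
Lemmas~\ref{lem:coarse} and~\ref{lem:pin},
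\[
\cZ(n)\le\sum_\eta\cZ(n-\eta)\Bigl\langle\prod_{ij\in\eta}e^{J_{ij}(\dd(\Phi_i)+\dd(\Phi_j)-1/2)}\Bigr\rangle_{n-\eta}
\le\cZ(0)\sum_\eta4^{ab}e^{-5\operatorname{gd}(\eta)}.
\]
Summing \eqref{eq:bad} over the possible sets of bad links in $\eta$ gives
$\tilde\E e^{-5\operatorname{gd}(\eta)}\le(e^{-5}+\varepsilon^{1/7})^{ab}$. By
Proposition~\ref{prop:sandwich} and Lemma~\ref{lem:coarse}, for large $\beta$,
\[
\langle\cos q\theta_\Gamma\rangle_{\Lambda,\beta}\le\bigl(16(e^{-5}+\varepsilon^{1/7})\bigr)^{ab}\le e^{-ab}.
\]
Lemma~\ref{lem:mono}(a) extends this to every box.
\end{proof}

\section{The upper bound: isolated charges and a diffuse wall}\label{sec:upper}

In this section the couplings are independent with law $\omega$, on all bonds of
$\Z^3$. We bound the loop from below.

\begin{proposition}\label{prop:upper}
There is $C'=C'(\beta,q)<\infty$ such that, for all $R,T\ge1$,
\[
-\log W^q_\beta(R,T)\le|q|\,\beta^Ce^{-S\beta/2}RT+C'(R+T).
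\]
\end{proposition}

\subsection{Large deviations of the flux}

Let $B$ be a box of sites. Sample the Villain model with couplings $t$ on the
union of the cubes of $B$. Lift each plaquette angle $\theta_p$, independently,
to a point of $\theta_p+2\pi\Z$ with probabilities proportional to
$\gamma_{t_p}$. This gives a real flow $\varphi$ on the bonds touching $B$, with
$\dv\varphi=2\pi m$ on $B$ for integer \emph{charges} $m$. Denote its law by
$P_{B,t}$, the expectation by $E_{B,t}$, and the joint law of $(t,\varphi)$ by
$\mathbf P_B$. We write $m(X):=\sum_{x\in X}m(x)$.

For complex $z$, Poisson summation gives
\[
\sum_{l\in\Z}\gamma_t(u+2\pi l)e^{iz(u+2\pi l)}=\sum_{k\in\Z}e^{-(k-z)^2/(2t)}e^{iku}.
\]
Integrating over the angles as in \eqref{eq:dual}, we obtain for real flows $\xi$
\begin{equation}\label{eq:char}
E_{B,t}\,e^{i\langle\xi,\varphi\rangle}=f_{B,t}(\xi),\qquad
E_{B,t}\,e^{\langle\xi,\varphi\rangle}\le e^{Q_t(\xi)/2}.
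\end{equation}
Call a bond \emph{weak} if $t_e<0.9\beta$.

\begin{lemma}\label{lem:LD}
Let $Y,Y'$ be disjoint sets of bonds touching $B$, with $|Y'|\le e^{\beta/5}$.
Let $\psi\in[-\pi,\pi]^Y$, and let $\cK\subseteq[-\frac1{10},\frac1{10}]^{Y'}$ be
nonempty, compact and convex. Then
\begin{multline*}
\mathbf P_B\bigl(\psi_e\varphi_e\ge\psi_e^2\text{ on }Y,\ \ \varphi|_{Y'}\in\cK,\ \ \text{no bond of $Y'$ is weak}\bigr)\\
\le3\,(C\beta)^{|Y|}\exp\bigl(-(\beta-C)\bigl(\cA(\psi)+\min\nolimits_\cK\cA\bigr)\bigr).
\end{multline*}
\end{lemma}

\begin{proof}
Let $b$ minimize $\cA$ on $\cK$. The first-order condition says that
$\sum_{Y'}(\varphi_e-b_e)\sin b_e\ge0$ when $\varphi|_{Y'}\in\cK$. Put
$\xi_e:=t_e\psi_e$ on $Y$, $\xi_e:=\beta\sin b_e$ on $Y'$, and $\xi_e:=0$
elsewhere. On the event in question,
$\langle\xi,\varphi\rangle\ge\sum_Yt_e\psi_e^2+\beta\sum_{Y'}b_e\sin b_e$. By
\eqref{eq:char}, its probability given $t$ is at most
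\[
\prod_{e\in Y}e^{-t_e\psi_e^2/2}\prod_{e\in Y'}\one_{t_e\ge0.9\beta}\,
\exp\Bigl(\frac{\beta^2\sin^2b_e}{2t_e}-\beta b_e\sin b_e\Bigr).
\]
Average over $t$ with Lemma~\ref{lem:one}(b), (c).
\end{proof}

\subsection{Charged clusters}

Put $r:=\lceil\beta^{1/c_0}\rceil$, $D:=r+4$ and $M:=2000(D+1)$. By
Lemma~\ref{lem:local}, $S_r\ge S-C/\beta$. A site is \emph{weak} if it is an end
of a weak bond. Join two sites if their distance is at most $D$ and at least one
of them is weak. The resulting classes are the \emph{clusters}, and $\cC_x$ is
the cluster of $x$. Clusters are connected in $\Z^3$, and every weak bond lies
inside a cluster.

Put $B_x:=\{x\}^{+(M+D)}$, a box with at most $\beta^C$ sites. Call $x$
\emph{regular} if fewer than $1000$ weak bonds touch $B_x$. We claim that
\begin{equation}\label{eq:regular}
\cC_x\subseteq\{x\}^{+M}\qquad\text{if $x$ is regular.}
\end{equation}
Otherwise $\cC_x$ contains a site at each distance $(2D+2)k$ from $x$, for
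$0\le k\le1000$. Each of these has a weak site within distance $D$. These weak
sites lie in $B_x$ at mutual distance at least $2$, so they belong to $1001$
distinct weak bonds, and $x$ is not regular.

Define $p_x:=P_{B_x,t}(m(\cC_x)\ne0)$ if $x$ is regular, and $p_x:=1$ otherwise.
By \eqref{eq:regular}, $p_x$ depends only on the couplings of the bonds touching
$B_x$.

\begin{lemma}[Charged clusters]\label{lem:charged}
$\E p_x\le\beta^Ce^{-S\beta}$.
\end{lemma}

\begin{proof}
We work under $\mathbf P_{B_x}$. Let $\tilde\varphi$ be the reduction of
$\varphi$ modulo $2\pi$ to $[-\pi,\pi]$, unchanged where $|\varphi_e|\le\pi$. Put
$\tilde m:=\dv\tilde\varphi/2\pi$; these are the charges of \cite{DT80}. Consider
four events:
\begin{enumerate}
\item[(E1)] $x$ is not regular;
\item[(E2)] two distinct sites of $B_x$, neither of them weak, have $m\ne0$;
\item[(E3)] some set of at most $1000$ bonds has $\sum\cA(\varphi_e)\ge4.9$;
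\item[(E4)] for some $y$ with $\{y\}^{+r}\subseteq B_x$, we have
$\tilde m=\pm\delta_y$ on $\{y\}^{+r}$.
\end{enumerate}

\emph{Step 1 (if $m(\cC_x)\ne0$, one of these events occurs).} Suppose that
(E1)--(E3) fail. Let $X$ be the set of sites of $\cC_x$ with $m\ne0$. Then
$m(X)\ne0$ and $X^{+D}\subseteq B_x$. Two sites of different clusters at distance
at most $D$ are both not weak. As (E2) fails, $m=0$ on $X^{+D}\setminus X$.

As (E3) fails, at most two bonds have $|\varphi_e|>\pi$. For the same reason, and
by Lemma~\ref{lem:S}(b), $\tilde m$ consists of at most one charge $+1$ and at
most one charge $-1$. The sets of bonds leaving $X^{+k}$ are disjoint for
different $k$. So $\tilde m(X^{+k})=m(X)\ne0$ for all but at most two
$k\in\{0,\dots,D\}$, and for each such $k$ the set $X^{+k}$ contains exactly one
site with $\tilde m\ne0$. Take one such $k\le2$ and one such $k\ge D-2$. The site
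is the same for both, and it satisfies (E4).

\emph{Step 2 (the events (E1) and (E2)).} By Lemma~\ref{lem:one}(b), (E1) has
probability at most $\beta^Ce^{-5\beta}$. If $y,y'$ are as in (E2), one of the
four flows $\xi=\nabla(\pm\delta_y\pm\delta_{y'})$ has
$\langle\xi,\varphi\rangle\ge4\pi$. Each of them has
$Q_t(\xi)\le14/(0.9\beta)$. By \eqref{eq:char} and Chernoff's bound, (E2) has
probability at most $\beta^C\exp(-0.9\beta(4\pi)^2/28)\le\beta^Ce^{-5\beta}$.

\emph{Step 3 (the event (E3)).} Define $\psi_e$ by truncating $\varphi_e$ to
$[-\pi,\pi]$ and then rounding towards zero to a multiple of $1/\beta$. Then
\[
\psi_e\varphi_e\ge\psi_e^2,\qquad\cA(\psi_e)\ge\cA(\varphi_e)-1/\beta,\qquad
|\tilde\varphi_e|\le\min(|\psi_e|+1/\beta,\pi).
\]
There are at most $\beta^C$ possible pairs $(Y,\psi|_Y)$ with $|Y|\le2000$.
Lemma~\ref{lem:LD} with $Y'=\emptyset$ therefore bounds the probability of (E3)
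by $\beta^Ce^{-4.9\beta}$.

\emph{Step 4 (the event (E4)).} Suppose that (E4) holds while (E1) and (E3) fail.
Let $Y$ consist of the bonds touching $B_x$ that are weak or have
$|\varphi_e|>\frac1{10}$, and let $Y'$ consist of the other bonds touching $B_x$.
Since $1000\,\cA(\frac1{10})>4.9$, we have $|Y|\le2000$. Fix $Y$, $\psi|_Y$, the
site $y$ and the sign, in one of at most $\beta^C$ ways.

Let $\cK$ be the set of $b\in[-\frac1{10},\frac1{10}]^{Y'}$ that extend to a flow
with $|b_e|\le\min(|\psi_e|+1/\beta,\pi)$ on $Y$ and with divergence
$\pm2\pi\delta_y$ on $\{y\}^{+r}$. This set is a projection of a compact
polytope, so it is compact and convex. It contains $\varphi|_{Y'}$, because
$\tilde\varphi$ is such an extension. By the definition of $S_r$,
\[
\cA(\psi|_Y)+\min\nolimits_\cK\cA\ge S_r-2000/\beta\ge S-C/\beta .
\]
By Lemma~\ref{lem:LD}, the total probability of this case is at most
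$\beta^Ce^{-S\beta}$. Since $S<4.9$, the lemma follows.
\end{proof}

\subsection{The diffuse wall}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Put $w:=\lceil|q|e^{S\beta/2}\rceil\ge M$ and
$\Sigma:=[1,R]\times[1,T]\times[-M,w+M]$. Take a box
$V\supseteq\Sigma^{+(M+D)}$. A site of $\Sigma$ is \emph{lateral} if
$x_1\in\{1,R\}$ or $x_2\in\{1,T\}$. In Steps 1 and~2 we fix couplings such that
\begin{equation}\label{eq:goodt}
p_x\le\tfrac14\text{ for all }x\in\Sigma,\quad\text{and no lateral site is within distance $D$ of a weak site.}
\end{equation}
Then every site of $\Sigma$ is regular, and every lateral site is a cluster by
itself.

\emph{Step 1 (the profile).} For $x\in\Sigma$ let $\hat x$ be the
lexicographically first site of $\cC_x$. By \eqref{eq:regular},
$|\hat x-x|\le M$. With $\ell(u):=\min(\max(u/w,0),1)$, define
\[
F(x):=q\bigl(\one_{x_3\ge1}-\ell(\hat x_3)\bigr)\ \text{ on }\Sigma,\qquad
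F:=0\ \text{ off }\Sigma,\qquad\alpha:=n-\nabla F .
\]
The function $F$ vanishes on the top and bottom faces of $\Sigma$. On a bond
$(x,y)$ inside $\Sigma$ we have $\alpha=q(\ell(\hat y_3)-\ell(\hat x_3))$. This
is $0$ if the bond is weak, and it is at most $|q|(2M+1)/w$ in modulus. The only
other bonds with $\alpha\ne0$ leave $\Sigma$ from lateral sites. They are not
weak, and $|\alpha|\le|q|$ on them. Hence
\begin{equation}\label{eq:energy}
Q_t(\alpha)\le\beta^Cq^2RT/w+C'(R+T).
\end{equation}
A cluster that meets both $\Sigma$ and its complement has no lateral site. Being
connected, it contains a site of the top or bottom face, and so $F$ is
integer-valued on it. On every cluster contained in $\Sigma$, the function $F$ is
constant modulo $1$. Therefore, up to an element of $\Z^V$,
$F=\sum_\cC c_\cC\one_\cC$ with real $c_\cC$, the sum running over the clusters
$\cC\subseteq\Sigma$.

\emph{Step 2 (decoupling).} Put $\cF:=-\log f_{V,t}$, which is periodic under
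$\nabla\Z^V$. By Lemma~\ref{lem:gauss}(a), (b),
\[
0\le\cF(\xi)\le Q_t(\xi)/2,\qquad\cF(\xi+\xi')\le2\cF(\xi)+2\cF(\xi').
\]
Iterating along a binary tree gives $\cF(\xi_1+\dots+\xi_k)\le2k\sum_l\cF(\xi_l)$.

Sort the clusters $\cC\subseteq\Sigma$ into $k:=(2M+2D+2)^3$ classes, according
to the coordinates of their first sites $x(\cC)$ modulo $2M+2D+2$. Within one
class, no bond touches two of the boxes $B_{x(\cC)}$. The lattices
$\nabla\Z^{B_{x(\cC)}}$ thus form an orthogonal direct sum inside $\nabla\Z^V$.
By Lemma~\ref{lem:gauss}(c) and \eqref{eq:char}, with $\cC$ running over one
class,
\[
f_{V,t}\Bigl(\sum_\cC c_\cC\nabla\one_\cC\Bigr)
\ge\prod_\cC E_{B_{x(\cC)},t}\cos\bigl(2\pi c_\cC\,m(\cC)\bigr)
\ge\prod_\cC(1-2p_{x(\cC)}).
\]
Since $-\log(1-2p)\le4p$ for $p\le\frac14$, we conclude that
\begin{equation}\label{eq:quenched}
\cF(n)\le2\cF(\alpha)+2\cF(\nabla F)\le Q_t(\alpha)+16k\sum_{x\in\Sigma}p_x .
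\end{equation}

\emph{Step 3 (averaging).} Let $u_x$, $x\in\Sigma$, be independent uniform
variables on $[0,1]$, independent of $t$. Let $\mathcal B_x$ be the event that
$u_x\le16kp_x$, or that $x$ is lateral and within distance $D$ of a weak site.
Given $t$, the probability that no $\mathcal B_x$ occurs is at most
$\exp(-16k\sum_xp_x)$, and it is zero unless \eqref{eq:goodt} holds. By
Proposition~\ref{prop:sandwich}, \eqref{eq:energy} and \eqref{eq:quenched},
\[
W^q_\beta(R,T)\ge\E f_{V,t}(n)\ge\exp\bigl(-\beta^Cq^2RT/w-C'(R+T)\bigr)\,\PP(\text{no $\mathcal B_x$ occurs}).
\]
Each $\mathcal B_x$ is independent of the family of all but at most
$d\le\beta^C$ of the others. By Lemmas~\ref{lem:charged} and~\ref{lem:one}(b),
its probability is at most $\beta^Ce^{-S\beta}$ if $x$ is not lateral, and at
most $\beta^Ce^{-\beta/200}$ if it is. Both are less than $1/(4d)$. Under this
condition the Lov\'asz local lemma \cite[Lemma~5.1.1]{AS16}, with weights
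$2\PP(\mathcal B_x)$, gives
$\PP(\text{no $\mathcal B_x$ occurs})\ge\prod_x(1-2\PP(\mathcal B_x))$.
Therefore, with a larger $C'$,
\[
-\log W^q_\beta(R,T)\le\beta^C\bigl(q^2/w+we^{-S\beta}\bigr)RT+C'(R+T).
\]
The choice of $w$ completes the proof.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{The chain}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bounds on $S$ are Lemma~\ref{lem:S}(a). Lemma~\ref{lem:mono}(b) with
$k=l\to\infty$ gives $-\log W^q_\beta(R,T)\ge\sigma_q(\beta)RT$ for all $R,T$,
which is the first inequality of (a). For $\beta\ge\beta_0$,
Lemma~\ref{lem:mono}(b) and Proposition~\ref{prop:lower} give
\[
W^q_\beta(R,T)^{LH}\le W^q_\beta(LR,HT)\le e^{-RT}.
\]
Hence $\sigma_q(\beta)\ge1/(LH)\ge\beta^{-C}e^{-S\beta/2}$. For $\beta<\beta_0$,
Lemma~\ref{lem:mono}(a) gives $\sigma_q(\beta)\ge\sigma_q(\beta_0)\ge c$. This
proves (a). For (b), divide the bound of Proposition~\ref{prop:upper} by $RT$ and
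let $\min(R,T)\to\infty$.
\end{proof}

\subsection{The order of the constants}

The exponent $c_0$ of Lemma~\ref{lem:local} and the threshold $\lambda$ of
Lemma~\ref{lem:pin} are absolute and are fixed first. The scales $H,L,r,D,M$ are
then functions of $\beta$ alone. Last, $\beta_0$ is chosen to meet the finitely
many largeness conditions on $\beta$. None of these conditions involves $q$, the
rectangle or the box.

\section{Corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
We use Fr\"ohlich's comparison \cite{Fr79}, with the constants obtained in the
proof of \cite[Proposition~9.1]{To26}. By invariance of Haar measure, we may write
each link variable as $e^{i\theta}U'$ and integrate over both $\theta$ and
$U'\in\mathsf G$. Given $U'$, the angles have density proportional to
$\exp\sum_pJ_p\cos(\theta_p-\psi_p)$, with some phases $\psi_p$ and with
$J_p=\beta|\operatorname{Tr}U'_p|\le N\beta$. For any such density, the
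inequality of Messager, Miracle-Sol\'e and Pfister \cite{MMP78} bounds the
modulus of the mean of $e^{i\theta_\Gamma}$ by
$\langle\cos\theta_\Gamma\rangle_{\Lambda,N\beta}$. Since
$|\operatorname{Tr}U'_\Gamma|\le N$, Theorem~\ref{thm:main}(a) gives the first
inequality. The second holds because $S/2<2.35$.
\end{proof}

As in \cite[Corollary~1.3]{To26}, one may add a Higgs field whose action is
unchanged when links are multiplied by phases, since it drops out of the
conditional law of the angles. Moreover, the Georgi--Glashow model at infinite
Higgs coupling reduces to the U(1) Wilson model \cite[Corollary~1.4]{To26}. Its
string tension is therefore also $\exp(-S\beta/2+O(\log\beta))$.

\end{document}
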